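\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{subsection}
\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\BC}{\mathbb C}\nc{\BR}{\mathbb R}\nc{\BZ}{\mathbb Z}
\nc{\BF}{\mathbb F}\nc{\BK}{\mathbb K}\nc{\Gm}{\mathbb G_m}
\nc{\CM}{\mathcal M}\nc{\CR}{\mathcal R}\nc{\CS}{\mathcal S}
\nc{\CL}{\mathcal L}\nc{\CV}{\mathcal V}\nc{\CX}{\mathcal X}
\nc{\CY}{\mathcal Y}\nc{\CE}{\mathcal E}\nc{\CZ}{\mathcal Z}
\nc{\ft}{\mathfrak t}\nc{\fb}{\mathfrak b}\nc{\fn}{\mathfrak n}
\nc{\fs}{\mathfrak s}\nc{\fq}{\mathfrak q}\nc{\fm}{\mathfrak m}
\nc{\ff}{\mathbf f}\nc{\bP}{\mathbf P}\nc{\bH}{\mathbf H}
\nc{\bmu}{\boldsymbol\mu}\nc{\eps}{\varepsilon}\nc{\wt}{\widetilde}
\nc{\gr}{\on{gr}}\nc{\Av}{\on{Av}}\nc{\Ext}{\on{Ext}}

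\begin{document}

\title{Lagrangian subvarieties of Coulomb branches and commuting pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a representation of a reductive group $G$. The zero fiber of the integrable system on the Coulomb branch of $(G,N)$ describes the regular part of the variety that Finkelberg, Ginzburg and Travkin attach to the dual of $T^*N$. If the weights of $N$ lie in an open half-space, we prove that its top homology, modulo the center of $G^\vee$, is dual to an explicit space of Lagrangian cycles in the fixed loci of commuting pairs on $T^*N$. No sphericity is assumed. This counts the irreducible components for every $N$ without zero weight, and for a partial resolution of every Coulomb branch of cotangent type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Dual Lagrangians}
Let $G$ be a connected complex reductive group of rank $r$, with maximal torus $T$, Weyl group $W$ and flag variety $\mathcal B$. For a hamiltonian $G$-variety $X$, let $\wt\Lambda_X$ be the zero level of the moment map of $X\times T^*\mathcal B$. Suppose that $X$ and $X^\vee$ are dual hyperspherical varieties in the sense of~\cite{bzsv}. Finkelberg, Ginzburg and Travkin~\cite[Conjectures 1.1.1, 1.1.2]{fgt} predict that $\wt\Lambda_X$ and $\wt\Lambda_{X^\vee}$ have equally many irreducible components, and that their top homologies match as $W$-modules.

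Hyperspherical varieties are rare, but the dual of $X=T^*N$ is defined for every representation $N$ of $G$~\cite{bfn3,gi}. It is usually singular. Its restriction to a Kostant slice is the Coulomb branch $\CM=\CM(G,N)$ of~\cite{bfn1}, with its integrable system $\CM\to\ft/W$. The zero fiber $\CM_0$ has pure dimension $r$. The components of $\wt\Lambda_{X^\vee}$ lying over the regular nilpotent orbit correspond to the orbits of the center $Z(G^\vee)$ on $\on{Irr}\CM_0$. We set
\[C=C(G,N):=\BC[\on{Irr}\CM_0]^{Z(G^\vee)}.\]

In the Springer correspondence, the sign twist exchanges the regular orbit and the zero orbit. Read with this twist, the above conjecture matches $C$ with the Lagrangian cycles on the zero moment level of $X$. For a Dynkin quiver, where $X$ need not be hyperspherical, the same statement is the familiar coincidence between the numbers of Mirkovi\'c--Vilonen cycles and of components of Lusztig's nilpotent variety.

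In this paper we find and prove the form that this duality takes for a general representation. The literal extension is false, see~\S\ref{example}. One has to add the fixed loci of commuting pairs of elements of $G$.

\subsection{Commuting pairs}
\label{pairs}
Let $\Gamma$ be the multiset formed by the nonzero weights of $N$ and by all the roots. We put $a_\gamma=1$ for a weight and $a_\gamma=-1$ for a root. We fix a finite $W$-stable set $\Gamma_0$ of nonzero characters that spans $\ft^*$ and contains all elements of $\Gamma$. A {\em chamber} is a component of the complement of their kernels in $\ft_\BR$.

A chamber $c$ determines a Borel subgroup $B_c$, the sum $N_c\subset N$ of the weight spaces that are nonnegative on $c$, and a proper map $\pi_c\colon G\times^{B_c}N_c\to N$. For $s,s'\in T$, let $\pi_c^{s,s'}$ be the induced map of fixed loci. The characteristic cycle $\Lambda_c^{s,s'}$ of $(\pi_c^{s,s'})_*\BC$ is a Lagrangian cycle in $X^{s,s'}=T^*N^{s,s'}$, supported on the zero moment level. We denote by $\ff(G,N)$ the linear span of the tuples
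\[\Lambda_c:=(\Lambda_c^{s,s'})_{s,s'\in T}.\]

On the dual side, a component $Z$ of $\CM_0$ degenerates to a union of the affine toric varieties attached to the chambers modulo $W$. Their multiplicities are denoted $\phi_Z(c)$, see~\S\ref{mult}. A character $\xi$ of $G$ defines a grading of $\BC[\CM]$. We call $Z$ {\em $\xi$-negative} if all functions of positive degree vanish on it.

\begin{thm}
\label{main}
\textup{(a)} For any $(G,N)$, the formula $\langle Z,\Lambda_c\rangle=\phi_Z(c)$ gives a well defined surjection $C(G,N)\to\ff(G,N)^*$.

\textup{(b)} If the weights of $N$ lie in an open half-space, this map is an isomorphism. For any character $\xi$, it identifies the cycles formed by $\xi$-negative components with the annihilator of those $\Lambda_c$ for which $c$ meets $\{\xi>0\}$.

\textup{(c)} The $\Lambda_c$ satisfy exactly the same linear relations as the following tuples of rational functions on $\ft$:
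\[\Big(\sum_{w\in W}\ \prod_{\substack{\gamma\in\Gamma,\ \gamma(wc)>0\\ \gamma(s)=\gamma(s')=1}}\Big(1+\frac{a_\gamma}\gamma\Big)\Big)_{s,s'\in T}.\]
\end{thm}

Only finitely many different entries occur in (c), so the count of components is reduced to linear algebra.

For an arbitrary $N$, part (b) applies to $G\times\Gm$, where $\Gm$ dilates $N$. Let $m$ be the projection to $\Gm$. Let $\ff_\pm\subset\ff(G\times\Gm,N)$ be spanned by the $\Lambda_c$ such that $c$ meets $\{\pm m>0\}$. Let $\CM^+\to\CM$ be the partial resolution defined by dilations~\cite[\S3(ix)]{bfn1}.

\begin{cor}
\label{all}
\textup{(a)} For any $(G,N)$, the number of $Z(G^\vee)$-orbits on the irreducible components of the zero fiber of $\CM^+$ is $\dim\ff_+$.

\textup{(b)} If $N$ has no zero weight, then $\dim C(G,N)=\dim(\ff_+\cap\ff_-)$.
\end{cor}

For quivers the fixed loci contribute nothing new. We obtain the dimension formula in the geometric Satake conjecture for Kac--Moody algebras~\cite[Conjecture 3.25]{bfn2}.

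\begin{cor}
\label{quiver}
For a quiver without loops, with dimension vector $(v_i)$ and framing $(w_i)$, put $\lambda=\sum w_i\omega_i$ and $\mu=\lambda-\sum v_i\alpha_i$. The attracting set in $\CM$ defined by the product of the determinants has exactly $\dim V(\lambda)_\mu$ irreducible components of dimension $r$.
\end{cor}

We do not treat the components of $\wt\Lambda_{X^\vee}$ over the other nilpotent orbits. If $N$ has a zero weight, our count is exact for $\CM^+$, but is only a lower bound for $\CM$ itself.

\subsection{Earlier work}
The count of components is checked in~\cite{fgt} for the basic classical Lie superalgebras. For further work in the hyperspherical setting see~\cite{bft,ksh,mqyz}. Corollary~\ref{quiver} goes back to~\cite{mv} in finite type and is due to Nakajima~\cite{na} in affine type $A$; see~\cite{bfg} for affine zastava spaces. The symplectic leaves of general Coulomb branches are studied in~\cite{we2}.

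Our functions $\phi_Z$ are analogues of the Duistermaat--Heckman measures of~\cite{bkk}. Such measures and equivariant multiplicities are compared with characters of modules over quantized Coulomb branches in~\cite{hkw,ll}. The modules $P_\eta$ of~\S\ref{modules} and their wall-crossing operators come from Webster's extended category~\cite{we1}.

The difficulty is that a component of $\CM_0$ is not known in advance to support a quantum module. We get around this in~\S\ref{upper} by integrating dimension vectors of classical modules over a real torus with respect to the Euler characteristic. Linear independence of the $\phi_Z$ is proved in~\S\ref{dual}, by deforming components inside the Kirwan--Ness strata of a Grothendieck--Springer family over $X^\vee$.

\section{Generalities}

\subsection{Setup}
Let $Y$ be the cocharacter lattice, let $R=\BC[\ft]$, and let $\fm\subset R^W$ be the ideal of $0$. Let $\BF$ be the space of functions on the set of chambers, and let $\Av\colon\BF\to\BF^W$ be the averaging operator. We use the norm $|\nu|=\sum_{\gamma\in\Gamma_0}|\gamma(\nu)|$ on $\ft_\BR$. We have $|\nu+\nu'|=|\nu|+|\nu'|$ iff $\nu$ and $\nu'$ lie in a common closed chamber. We put
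\[e_\nu=\prod_{\psi(\nu)<0}\psi^{\lceil-\psi(\nu)\rceil}\Big/\prod_{\alpha(\nu)>0}\alpha^{\lfloor\alpha(\nu)\rfloor}.\]
Here and below, $\psi$ runs over the weights of $N$ with multiplicities, and $\alpha$ runs over the roots.

A {\em flat} is an intersection of kernels of elements of $\Gamma$ in $\ft$. For a flat $L$, the connected centralizer and the fixed subspace are denoted $G^L$ and $N^L$. The objects attached to this pair carry the superscript $L$. We use the same notation for $s\in T$ and for pairs $s,s'$. The set $\Gamma_0$ is kept the same for all these pairs.

Let $A=\BC[\CM]$, and let $\BK=\bigoplus_{\lambda\in Y}\BC(\ft)z^\lambda$ be the group algebra of $Y$ over $\BC(\ft)$. We filter $\BK$ by the largest norm of an exponent. We need the following facts from~\cite[\S\S5,6]{bfn1}.

\smallskip
(A1) The algebra $A$ is finitely generated and free over $R^W$. Localization embeds $R\otimes_{R^W}A$ in $\BK$, and $A$ in $\BK^W$. The group $Z(G^\vee)\subset T^\vee$ acts by rescaling the $z^\lambda$.

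(A2) For dominant $\lambda\in Y$ there is an element $r_\lambda\in A$ equal to $\sum_{\nu\in W\lambda}e_\nu z^\nu$ plus terms of smaller norm. We have $\gr A=\bigoplus_\lambda R^{W_\lambda}r_\lambda$, where $W_\lambda$ is the stabilizer.

(A3) The subalgebras $RA$ and $RA^L$ of $\BK$ coincide after inverting the elements of $\Gamma$ that do not vanish on $L$.

\subsection{Multiplicities}
\label{mult}
In $\gr A$ the product $r_\lambda r_\mu$ equals $r_{\lambda+\mu}$ if $\lambda,\mu$ lie in a common closed chamber, and vanishes otherwise. Hence $\gr A$ is finitely generated. For a dominant chamber $c$ it contains the semigroup ring $K_c=\BC[\bar c\cap Y]$. The irreducible components of $\on{Spec}(\gr A/\fm\gr A)$ are the $\on{Spec}K_c$.

Let $E$ be a finitely generated $A$-module killed by a power of $\fm$. We choose a good filtration and put
\[\phi_E(c)=\on{rank}_{K_c}\gr E.\]
This is the multiplicity of $\gr E$ along $\on{Spec}K_c$. We extend $\phi_E$ to an element of $\BF^W$. As usual for multiplicities in top dimension, $\phi_E$ is independent of the filtration, additive in $E$, and zero iff $\dim\on{supp}E<r$. So it depends only on the $r$-cycle of $E$. We write $\phi_Z=\phi_{\BC[Z]}$. This function is nonzero and depends only on the $Z(G^\vee)$-orbit of $Z$. We obtain a linear map $\phi\colon C\to\BF^W$.

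\subsection{Specialization}
Let $\CM'=\CM\times_{\ft/W}\ft$. For a flat $L$, let $L^\circ$ be the complement in $L$ of all smaller flats. Translations by $L$ preserve $RA^L$, so (A3) gives $\CM'|_{L^\circ}=L^\circ\times\CM^L_0$. Given $D\in C^L$, we take the closure of $L^\circ\times D$ in $\CM'|_L$, apply the Gysin pullback to $0\in L$, and divide by $[W:W^L]$. This defines a map $\sigma_L\colon C^L\to C$. Clearly $\sigma_{wL}(wD)=\sigma_L(D)$.

\begin{lem}
\label{spec}
\textup{(a)} For $u\in L^\circ$, the cycle $[W:W^L]\sigma_L(D)$ is the limit of $\{\tau u\}\times D$ as $\tau\to0$.

\textup{(b)} For $L\subset L'$ we have $\sigma_{L'}=\sigma_L\sigma^L_{L'}$.

\textup{(c)} We have $\phi\sigma_L=\Av\phi^L$.
\end{lem}

\begin{proof}
The Gysin pullback can be computed in two steps, through any intermediate linear subspace. By flatness, every component of $\CM'$ over this subspace dominates it. So the intermediate cycle is determined by its generic part. This proves (a) and (b).

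For (c), let $Z$ be a component of $\CM_0^L$. Let $E$ be the coordinate ring of the closure of the family $\{\tau u\}\times Z$. It is a finitely generated $A[\tau]$-module, flat over $\BC[\tau]$. For a good filtration, $\gr E\otimes_{K_c}\on{Frac}K_c$ is finitely generated over $(\on{Frac}K_c)[\tau]$. Its derived fibers at $\tau=0$ and $\tau=1$ have equal Euler characteristics. Hence $\gr(E/\tau E)$ and $\gr(E/(\tau-1)E)$ have equal ranks over $K_c$.

The second module is $\gr\BC[Z]$. For $\lambda\in c\cap Y$, the element $r_\lambda$ acts on it as the sum of the $r^L_{w\lambda}$, $w\in W^L\backslash W$, with coefficients invertible at $u$. So its rank is $\sum_{w\in W^L\backslash W}\phi^L_Z(wc)$.
\end{proof}

\section{Linear side}

\subsection{Setup}
By the decomposition theorem, $\CS_c=\pi_{c*}\BC[\dim(G\times^{B_c}N_c)]$ is a direct sum of shifted simple equivariant perverse sheaves $\CL$. Let $m_{c\CL}(q)$ be the graded multiplicity of $\CL$. Let $H_\gamma\in\BF$ be the characteristic function of $\{\gamma>0\}$. We consider three subspaces of $\BF$:
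\begin{align*}
\CX(G,N)&=\on{span}\{c\mapsto m_{c\CL}(1)\},\\
\CE(G,N)&=\on{span}\{c\mapsto\chi(\pi_c^{-1}(v)) : v\in N\},\\
\CY(G,N)&=\on{span}\Big\{\prod_{\gamma\in\Gamma}\big(1+a_\gamma H_\gamma/\gamma(t)\big) : t\in\ft\text{ generic}\Big\}.
\end{align*}

\begin{prop}
\label{linear}
We have
\[\CX(G,N)=\sum_{s\in T}\Av\CE(G^s,N^s)=\sum_{s\in T}\Av\CY(G^s,N^s).\]
\end{prop}

The proof is given in~\S\ref{linear proof}. We define
\[\CV=\CV(G,N):=\sum_{s\in T}\Av\CX(G^s,N^s).\]
Applying the proposition to each pair $(G^s,N^s)$, we get
\begin{equation}
\label{V}
\CV=\sum_{s,s'}\Av\CE(G^{s,s'},N^{s,s'})=\sum_{s,s'}\Av\CY(G^{s,s'},N^{s,s'}).
\end{equation}
The map $\pi_c^{s,s'}$ is the disjoint union of the maps $\pi_{wc}$ of the pair $(G^{s,s'},N^{s,s'})$, over $w\in W^{s,s'}\backslash W$. A characteristic cycle determines the constructible function of Euler characteristics, and conversely. So the first equality in~\eqref{V} identifies $\CV$ with $\ff(G,N)^*$. The second one is Theorem~\ref{main}(c).

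\subsection{The Varchenko matrix}
We filter $\BF$ by the degree in the functions $H_\gamma$, $\gamma\in\Gamma_0$. By~\cite{vg}, a product of $k$ such functions with linearly dependent $\gamma$ has degree less than $k$. Moreover, $\gr_k\BF$ is the direct sum of the top Orlik--Solomon spaces of the intersections $L$ of codimension $k$. Here $\ft_\BR/L_\BR$ is given an orientation. For a basis $B$ of $L^\perp$, the symbol $\bar H_B$ of $\prod_{\gamma\in B}H_\gamma$ corresponds to $\omega_B=\bigwedge_{\gamma\in B}d\log\gamma$, with $B$ ordered positively. Thus
\[\mathsf S=\sum_{B\subset\Gamma\text{ independent}}a_B\,\bar H_B\otimes\bar H_B,\qquad a_B=\prod_{\gamma\in B}a_\gamma,\]
is the Shapovalov form of~\cite{sv}, where the weight of a hyperplane is the sum of the $a_\gamma$ with this kernel. Let $d(c,c')$ be the sum of the $a_\gamma$ over all $\gamma\in\Gamma$ separating $c$ and $c'$.

\begin{lem}
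\label{varchenko}
For generic $q$, the matrix $\big(\sum_{w}q^{d(c,wc')}\big)_{c,c'}$ has rank $\dim(\on{Im}\mathsf S)^W$.
\end{lem}

\begin{proof}
Consider the rank one local system on the complement of the arrangement with monodromy $q^{2a}$ around a hyperplane of weight $a$. Let $\mathcal I$ be its intermediate extension. We use two known results.

First, the generalized vanishing cycles functor $\Phi_0$ is exact, and takes the map from the $!$-extension to the $*$-extension to the matrix $\mathsf V=(q^{d(c,c')})$~\cite[\S\S3,4]{fs}. So $\on{rank}\mathsf V=\dim\Phi_0(\mathcal I)$. This is the sum of the multiplicities in the characteristic cycle of $\mathcal I$, see~\cite[(0.3)]{ks}.

Second, for $q\ne1$ close to $1$, the sheaf $\mathcal I$ corresponds to the quiver $D$-module whose space at $L$ is the $L$-component of $\on{Im}\mathsf S$~\cite{kv}. The dimensions of these spaces are the same multiplicities. Hence $\on{rank}\mathsf V=\on{rank}\mathsf S$ for generic $q$.

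Put $\kappa=(1-q)/(1+q)$. As an element of $\BF\otimes\BF$, the matrix $\mathsf V$ is proportional to
\[\prod_{\gamma\in\Gamma}\big(1+\kappa a_\gamma(2H_\gamma-1)\otimes(2H_\gamma-1)\big).\]
Split the filtration of $\BF$ equivariantly, and rescale degree $k$ by $(4\kappa)^{-k/2}$. The product then tends to $\mathsf S$ as $\kappa\to0$. So $\on{rank}\mathsf V\geq\on{rank}\mathsf S$ on every isotypic component of $W$. The total ranks agree, so equality holds on each component, in particular on the invariants.
\end{proof}

\subsection{Proof of Proposition~\ref{linear}}
\label{linear proof}
We prove two inclusions and then compare dimensions.

The equivariant Chern--Schwartz--MacPherson class~\cite{oh} is linear on invariant constructible functions and commutes with proper direct images. By localization, its value on $\pi_{c*}1$ is
\[\prod_{\psi\ne0}\psi\cdot\sum_{w\in W}\prod_{\gamma(wc)>0}(1+a_\gamma/\gamma).\]
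Hence $\Av\CY(G,N)\subset\CE(G,N)$, and likewise for each $(G^s,N^s)$.

Paving the fiber product of $\pi_c$ and $\pi_{c'}$ according to the relative position of flags, we find
\begin{equation}
\label{euler}
\sum_kq^k\dim\Ext^k_G(\CS_c,\CS_{c'})=(1-q^2)^{-r}\sum_{w\in W}q^{d(c,wc')}.
\end{equation}
The paving also shows that there are no odd extensions between the unshifted complexes $\pi_{c*}\BC$. So a given $\CL$ occurs in all of them with shifts of one parity.

Every pair $(G^s,N^s)$ comes from an $s$ of finite order. For $v\in N^s$, the Lefschetz formula gives
\[\chi(\pi_c^{-1}(v)^s)=\sum_\CL\pm m_{c\CL}(1)\on{tr}(s,\CL_v),\]
with signs independent of $c$. Hence $\Av\CE(G^s,N^s)\subset\CX(G,N)$.

By the relative hard Lefschetz theorem, $m_{c\CL}(q)=m_{c\CL}(q^{-1})$. So the matrix~\eqref{euler} equals $m(q)\,g(q)\,{}^tm(q)$, where $g(q)=1+O(q)$ records the extensions between simple perverse sheaves. Over the field $\BR(\!(q)\!)$, ordered so that $q$ is infinitesimal, $g(q)$ is positive definite. So~\eqref{euler} has the same rank as $m(q)$. By Lemma~\ref{varchenko},
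\[\dim\CX(G,N)=\on{rank}m(1)\leq\dim(\on{Im}\mathsf S)^W.\]

It remains to show that $\on{Im}\mathsf S\subset\gr\big(\sum_s\CY(G^s,N^s)\big)$. Take the part of degree $-k$ in $t$ of the product defining $\CY(G^s,N^s)$. Its symbol in $\gr_k\BF$ is $\sum_Ba_B\bar H_B/\prod_{\gamma\in B}\gamma(t)$, summed over the independent $k$-element subsets $B\subset\Gamma^s$.

Let $i(B)$ be the index of $\BZ B$ in its saturation, and let $n$ be divisible by all $i(B)$. Sum over the $s\in T$ with $s^n=1$. Each $B\subset\Gamma$ then occurs $i(B)n^{r-k}$ times. Next, send $t$ to infinity in a generic direction of a flat $L$ of codimension $k$. Only the bases of $L^\perp$ survive. For these, $i(B)/\prod_{\gamma\in B}\gamma$ is the ratio of $\omega_B$ and a fixed volume form on $\ft/L$. Thus we obtain the contraction of the $L$-component of $\mathsf S$ with evaluation at $t$. As $t$ and $L$ vary, these elements span $\on{Im}\mathsf S$. \hfill$\Box$

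\section{Coulomb side}

\subsection{Setup}
Since $\CV=\ff(G,N)^*$, Theorem~\ref{main}(a) is equivalent to the following statement.

\begin{prop}
\label{image}
We have $\phi(C)=\CV$.
\end{prop}

The two inclusions are proved in~\S\S\ref{upper},\ref{lower}, after some preparation in~\S\ref{modules}.

\subsection{Modules indexed by the apartment}
\label{modules}
Let $\zeta$ be the loop variable. For $\eta\in\ft_\BR$, let $\mathbf N_\eta\subset N(\!(\zeta)\!)$ be the product of the spaces $N_\psi\zeta^n$ with $\psi(\eta)+n\geq0$. Let $\mathbf G_\eta$ be the parahoric subgroup whose Lie algebra is defined in the same way. It acts on
\[\CR_\eta=\{(gG[\![\zeta]\!],v) : v\in gN[\![\zeta]\!]\cap\mathbf N_\eta\}.\]
Borel--Moore homology is defined by finite dimensional approximation, as in~\cite{bfn1}.

We push $H_*^T(\CR_\eta)$ forward to the bundle with fibers $gN[\![\zeta]\!]$ over the affine Grassmannian. Then we apply the Thom isomorphism and localization, and send the class of the point $\zeta^\lambda$ to $z^{\eta+\lambda}$. This identifies $H_*^T(\CR_\eta)$ with an $R$-submodule
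\[P_\eta\subset z^\eta\BK=\bigoplus_{\nu\in\eta+Y}\BC(\ft)z^\nu.\]
It depends only on $\eta+Y$, and $P_0=RA$.

We call $\eta$ {\em regular} if $\gamma(\eta)\notin\BZ$ for all $\gamma\in\Gamma_0$. Then the $\mathbf G_\eta$-orbits in the affine Grassmannian are cells indexed by $\nu\in\eta+Y$, and $\CR_\eta$ is a vector bundle over each cell. The Bruhat order is generated by the moves $\nu\mapsto\nu-k\alpha^\vee$ with $0<k<\alpha(\nu)$, which decrease the norm. Hence $P_\eta$ has an $R$-basis
\begin{equation}
\label{basis}
b_\nu=e_\nu z^\nu+\text{terms of smaller norm},\qquad\nu\in\eta+Y.
\end{equation}
Any family of elements of $P_\eta$ of this form is a basis.

Now let $x\in\ft_\BR$ be arbitrary, and put $s=\exp(2\pi ix)$. For $u\in c$ and small $\eps>0$, we set
\[P_{x,c}=z^{-\eps u}P_{x+\eps u}\subset P_x,\qquad\bP_x=\bigoplus_cP_{x,c}.\]
Let $\CS^s=\bigoplus_c\CS_c^s$ be the sum of the sheaves attached to $(G^s,N^s)$, and let $\bH^s=\Ext^\bullet_{G^s}(\CS^s,\CS^s)$.

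\begin{lem}
\label{P}
\textup{(a)} The algebra $\bH^s$ acts on $\bP_x$ by matrices with entries in $\BC(\ft)\rtimes W^s$.

\textup{(b)} Let $\eta,u\in c$, with $\eta$ and $\eta+u$ regular. There is a map $\tau\colon P_\eta\to P_{\eta+u}$ composed of elements of $\BC(\ft)\rtimes W$ and of multiplications by $z^{t_iu}$, where $t_i>0$ and $\sum t_i=1$. For $f\in R$, this composition takes $fe_\eta z^\eta$ to $fe_{\eta+u}z^{\eta+u}$ plus terms of smaller norm.

\textup{(c)} For regular $\eta$, multiplication makes $P_\eta$ a finitely generated $A$-module, and the norm filtration is good. The operators in \textup{(a)} and \textup{(b)} are $A$-linear.
\end{lem}

\begin{proof}
(a) The Levi factor of $\mathbf G_x$ is $G^s$. Its Weyl group acts on $P_x$ by $fz^\nu\mapsto w(f)z^{w\nu}$. Projection to the terms with $\psi(x)+n=0$ defines an equivariant map $p\colon\CR_x\to N^s$, and $\CR_{x+\eps u}=p^{-1}(N_c^s)$. So up to a shift,
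\begin{equation}
\label{ext}
P_{x,c}=\Ext^\bullet_{G^s}(\CS_c^s,p_*\omega),
\end{equation}
where $\omega$ is the dualizing complex. This gives the action.

Consider the direct image of the constant sheaf on $G^s\times^{B^s_c}N^s$. Its $\Ext$ algebra is the nil-Hecke algebra, acting on $P_x$ in the usual way. By localization, its restriction map to the shifted $\CS_c^s$ becomes invertible over the fraction field of $R^{W^s}$. This proves the claim about the entries.

(b) We move along the segment from $\eta$ to $\eta+u$. Between the walls $\gamma\in\BZ$, $\gamma\in\Gamma$, we multiply by the appropriate $z^{t_iu}$. At a point $x$ on a wall we apply
\[P_{x,-c}\subset P_x\longrightarrow P_x\longrightarrow P_{x,c}.\]
The first arrow is the Demazure operator $f\mapsto\sum_{w\in W^s}w\big(f/\prod_{\alpha(c)>0}\alpha\big)$. The second one is the Gysin map, which is multiplication by $\prod_{\psi(c)<0}\psi$. Both products are taken over $\Gamma^s$. The term with $w=1$ multiplies the leading coefficient by $e_{x+\eps u}/e_{x-\eps u}$. The other terms replace $x\in c$ by $wx\notin\bar c$, so they have smaller norm after the next step.

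(c) The same construction works on the segment from $0$ to a regular $\nu$, if at $0$ we apply only the Gysin map. So we may take $b_\nu=\tau(1)$. All our operators commute with multiplication by $\BK^W$. Hence $ab_\nu=\tau(a)\in P_\nu$ for $a\in A$. For a dominant chamber $c$, the definition of $e_\nu$ gives
\begin{equation}
\label{shift}
r_\lambda b_\nu=b_{\nu+w\lambda}\ \text{ in }\gr P_\eta\qquad(\lambda\in\bar c\cap Y,\ \nu\in wc).
\end{equation}
So $\gr P_\eta$ is finitely generated over $\gr A$.
\end{proof}

\subsection{Integration over the torus}
\label{upper}
Let $Z$ be a component of $\CM_0$, with prime ideal $I$. We prove that $\phi_Z\in\CV$.

Let $\nu^+$ be the dominant conjugate of $\nu$. We put $v(\nu)=(|\nu|,\nu^+)\in\BR\times\ft_\BR$, and order this group lexicographically, using a basis of $Y$. The function $v$ is $W$-invariant. We have $v(\nu+\nu')\leq v(\nu)+v(\nu')$, with equality inside a closed chamber.

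Every comparison of $v(\eta+\lambda)$ with $v(\eta+\mu)$, for $\lambda,\mu\in Y$, is decided by the position of $\eta$ relative to finitely many families of hyperplanes $\{\ell\in\BZ\}$, where $\ell$ is a nonzero integral linear form. We include the elements of $\Gamma_0$ among these forms. The components of the complement of these hyperplanes are called {\em cells}, and their points are called {\em generic}. For generic $\eta$, the function $v$ is injective on $\eta+Y$.

For generic $\eta$, we filter $P_\eta$ by the largest value of $v$ on an exponent. This induces a filtration of $E_\eta=P_\eta/IP_\eta$. Let $h(\eta)$ be the dimension of its graded piece of index $v(\eta)$. By~\eqref{basis} this piece is a quotient of $R/\fm R$, so $h\leq|W|$. The function $h$ is constant on cells.

\begin{lem}
\label{polyhedral}
On the generic points of a chamber $c$, the function $h$ is a finite integral combination of characteristic functions of open polyhedra with recession cone $\bar c$.
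\end{lem}

\begin{proof}
Let $\eta,u\in c$, with $\eta$ and $\eta+u$ generic. The map $\tau$ of Lemma~\ref{P} is $A$-linear and raises the filtration by at most $v(u)$. We have $v(\eta)+v(u)=v(\eta+u)$, and $\tau$ maps the graded piece of index $v(\eta)$ onto that of index $v(\eta+u)$. Hence
\[h(\eta+u)\leq h(\eta).\]
So the set of cells in $c$ on which $h\leq k$ is stable under the monoid $\bar c\cap Y$. There are finitely many cells modulo $Y$. By Dickson's lemma, this set is generated by finitely many cells $\Delta_j$. The inequality shows that $\{h\leq k\}$ is the set of generic points of $\bigcup_j(\Delta_j+c)$. It remains to apply inclusion and exclusion.
\end{proof}

Let $h_\infty(c)$ be the sum of the coefficients in this combination. It is the value of $h$ on a sufficiently deep translate of $c$. Passing from the norm filtration to its refinement by $v$ is a Gr\"obner degeneration, so it preserves multiplicities in top dimension. Hence~\eqref{shift} gives
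\[\phi_{E_\eta}(c)=\sum_{w\in W}h_\infty(wc).\]
The module $P_\eta$ is faithful, so $E_\eta$ has support $Z$. Thus $\phi_Z$ is a positive multiple of $\Av h_\infty$.

Choose a general vector $u\in c$, and let $\Pi=\{|x|\leq n\}$ with $n$ large. We claim that
\begin{equation}
\label{integral}
h_\infty(c)=\int_\Pi h(x+\eps u)\,d\chi(x).
\end{equation}
Here $\eps>0$ is infinitesimal, and $\chi$ is the Euler characteristic with compact supports.

By Lemma~\ref{polyhedral}, it suffices to consider a polyhedron $Q$ all of whose faces meet $\Pi$. We must show that $\{x\in\Pi : x+\eps u\in Q\}$ has Euler characteristic $1$ if $u$ lies in the recession cone of $Q$, and $0$ otherwise. This set is obtained from the polytope $\bar Q\cap\Pi$ by removing the facets of $\bar Q$ whose outer normal is positive on $u$. In the first case there are no such facets. In the second case their union projects along $u$ homeomorphically onto a convex set, so it is contractible. Intersecting with $\Pi$ does not change the nerve of its cover by facets. So the removed compact set has Euler characteristic $1$. This proves~\eqref{integral}.

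We now push the integral forward to the torus $\ft_\BR/Y$. The points $x'+\eps u$ with $x'\in(x+Y)\cap\Pi$ form an initial segment of $x+\eps u+Y$. So the sum of their $h$-values is the dimension of the image $E_{x,c}^{\leq n}$ of $P_{x,c}^{\leq n}$ in $P_{x,c}/IP_{x,c}$. Therefore
\[h_\infty(c)=\int_{\ft_\BR/Y}\dim E^{\leq n}_{x,c}\;d\chi(x).\]

By Lemma~\ref{P}, $\bigoplus_cE_{x,c}^{\leq n}$ is a finite dimensional $\bH^s$-module. The idempotent of $\CS_c^s$ splits according to the decomposition of $\CS_c^s$ into shifted simple perverse sheaves. Hence the function $c\mapsto\dim E^{\leq n}_{x,c}$ lies in $\CX(G^s,N^s)$. The integral is a finite signed sum of such functions. So $\Av h_\infty\in\CV$, and $\phi(C)\subset\CV$.

\subsection{Construction of cycles}
\label{lower}
Every pair $(G^s,N^s)$ arises from some $x\in\ft_\BR$. Let $\CL$ be a simple constituent of $\CS^s$, and let $U$ be its multiplicity space. It is an $\bH^s$-module killed by $\fm$. So
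\[E=\bP_x\otimes_{\bH^s}U\]
is a finitely generated $A$-module killed by $\fm$.

For the norm filtration, $\gr\bP_x$ is the direct sum of the contributions to~\eqref{ext} of the $\mathbf G_x$-orbits in the affine Grassmannian. These orbits are indexed by $\nu\in(x+Y)/W^s$. If $\nu$ lies in a chamber $c'$, the part of $\CR_x$ over the orbit is an affine space bundle over $G^s\times^{B^s_{-c'}}N^s_{-c'}$. Its contribution is therefore the projective module $\Ext^\bullet(\CS^s,\CS^s_{-c'})$.

Let $c$ be a dominant chamber. By~\eqref{shift}, the elements $r_\lambda\in K_c$ identify the contributions of the points of each chamber $wc$ with one another. For $\lambda\in c$ they send every other contribution into one of these or to zero. Hence
\[\on{Frac}K_c\otimes_{K_c}\gr\bP_x\cong\bigoplus_{w\in W^s\backslash W}\on{Frac}K_c\otimes\Ext^\bullet(\CS^s,\CS^s_{-wc}).\]
This is flat over $\bH^s$. So the spectral sequence from $\on{Tor}^{\bH^s}(\gr\bP_x,U)$ to $\on{Tor}^{\bH^s}(\bP_x,U)$ degenerates over $\on{Frac}K_c$, and
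\[\phi_E(c)=\sum_{w\in W^s\backslash W}m_{-wc,\CL}(1).\]
Thus $\phi(C)$ contains the image of $\CV$ under $c\mapsto-c$. In particular $\dim\phi(C)\geq\dim\CV$. Together with~\S\ref{upper}, this proves Proposition~\ref{image}. \hfill$\Box$

\section{The dual variety}
\label{dual}

\subsection{Setup}
We identify $\mathfrak g^\vee$ with its dual, and $\ft^\vee$ with $\ft$, by an invariant form that is rational and positive on cocharacters. Let $J\to\ft/W$ be the universal centralizer of $G^\vee$. It acts on $\CM$. Over the generic point of $\ft$ this is the action of $T^\vee$ on $\BK$.

We use the following result of Ginzburg~\cite[Theorems 1.3.2, 3.2.4]{gi}. The dual $X^\vee$ is an affine Poisson variety of finite type with a hamiltonian $G^\vee$-action. It is the affine closure of its open part $(G^\vee\times\CM)/J$, on which the moment map $\bmu$ takes regular values. In particular $X^\vee/\!\!/G^\vee=\ft/W$.

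Let $\wt X$ be the variety of pairs $(x,\fb)$, where $x\in X^\vee$ and $\fb\subset\mathfrak g^\vee$ is a Borel subalgebra containing $\bmu(x)$. It has a natural invariant map $\mathsf q\colon\wt X\to\ft$, with zero fiber $\wt\Lambda_{X^\vee}$. The regular part of $\wt X$ is $(G^\vee\times\CM')/J$. The fiber of $J$ at $0$ is the product of $Z(G^\vee)$ and a connected group. So the $Z(G^\vee)$-orbits on $\on{Irr}\CM_0$ correspond to the components of $\mathsf q^{-1}(0)$ that meet the regular part.

\begin{prop}
\label{deform}
For any character $\xi$ of $G$, the space $C$ is spanned by the cycles formed by $\xi$-negative components and by the subspaces $\sigma_L(C^L)$ with $\xi|_L\ne0$.
\end{prop}

We prove this in~\S\ref{KN}, and deduce Theorem~\ref{main}(b) in~\S\ref{independence}.

\subsection{Kirwan--Ness strata}
\label{KN}
We view $\xi$ as a central cocharacter of $G^\vee$. The sign is normalized so that a component is $\xi$-negative iff all its points are attracted by $\xi$, that is, have a limit under $\xi(\tau)$ as $\tau\to0$.

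The torus $T^\vee$ has finitely many isotropy subalgebras $\fs\subset\ft$ on $X^\vee$. Let $\theta_\fs$ denote the orthogonal projection of $\theta$ to $\fs$. We choose a generic strictly dominant rational $\theta$ close to $\xi$, so that:

\smallskip
(i) the lengths of the $\theta_\fs$ are pairwise distinct;

(ii) a root vanishing on $\theta_\fs$ vanishes on $\fs$;

(iii) if $\xi\in\fs$, every point of $X^\vee$ attracted by $\theta_\fs$ is attracted by $\xi$.
\smallskip

\noindent For (iii), embed $X^\vee$ in a representation and note that $\theta_\fs$ is close to $\xi$.

The variety $\wt X$ is projective over $X^\vee$. We use the Kirwan--Ness stratification $\wt X=\bigsqcup S_\beta$ for the ample rational line bundle on the flag variety defined by $\theta$, see~\cite[\S\S12,13]{ki} and~\cite[\S2.1]{hl}. We recall its properties. The index $\beta$ is a rational cocharacter, possibly zero, with parabolic subgroup $P_\beta$ and Levi subgroup $G_\beta$. We have $S_\beta=G^\vee\times^{P_\beta}V_\beta$. Here $V_\beta$ is the set attracted by $\beta$ to the semistable locus $V_\beta^0$ of $G_\beta$ in $\wt X^\beta$, for the linearization shifted by $\beta$. The boundary of $S_\beta$ lies in strata with longer $\beta$.

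The projection $V_\beta\to V_\beta^0$ is affine, and these two varieties have the same good quotient by $G_\beta$. This quotient is projective over $(X^\vee)^\beta/\!\!/G_\beta$, which is finite over $X^\vee/\!\!/G^\vee$ by~\cite{luna}. So it is proper over $\ft$.

Let $y=(x,\fb)\in V_\beta^0$ have a closed $G_\beta$-orbit. Its stabilizer in $G_\beta$ is reductive and solvable, so the identity component is a torus $\mathsf T$. After conjugating both $y$ and $\beta$, we may assume that $\fb=\ft\oplus\fn$ is standard and $\mathsf T\subset T^\vee$. Then $\fs=\on{Lie}\mathsf T$ is the isotropy subalgebra of $x$ in $\ft$, and it contains $\beta$. Semistability implies that $\theta-\beta$ is orthogonal to $\fs$. So $\beta=\theta_\fs$. By (i), $\fs$ depends only on the stratum.

\begin{lem}
\label{field}
Let $u\in\ft$ be orthogonal to $\fs$. Near each of its points, $V_\beta$ has a vector field whose image under $\mathsf q$ is the constant field $u$.
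\end{lem}

\begin{proof}
The condition is open and $G_\beta$-invariant. So it suffices to check it at a point $y$ as above. Near $y$, the variety $V_\beta$ is a fiber bundle over the $P_\beta$-orbit of $\fb$. Its fiber is
\[V'=\{x'\in X^\vee\text{ attracted by }\beta : \bmu(x')\in\fb\}.\]
Write $\bmu_a$ for the component of $\bmu$ along $a\in\mathfrak g^\vee$. On the attracting set, $\bmu$ takes values in $\on{Lie}P_\beta$. So $V'$ is cut out there by the $\bmu_a$ with $a\in\fn_{\leq0}$, where the subscript refers to the $\beta$-weights.

Put $\fq=\fs^\perp\oplus\fn_{\leq0}$, where $\fs^\perp\subset\ft$. The stabilizer of $y$ in $G^\vee$ lies in $P_\beta$, and its Lie algebra meets $\on{Lie}G_\beta$ in $\fs$. Hence the action map $\fq\to T_xX^\vee$ is injective. Choose a $\mathsf T$-eigenbasis $a_i$ of $\fq$ and $\mathsf T$-eigenfunctions $f_j$ such that the matrix $\{f_j,\bmu_{a_i}\}$ is the identity at $x$. Where this matrix is invertible, there is a unique derivation $\delta=\sum_jg_j\{f_j,-\}$ with $\delta\bmu_a=(u,a)$ for all $a\in\fq$. By uniqueness it is $\mathsf T$-invariant. So it is tangent to the attracting set, and hence to $V'$.

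For $a\in\fs$, the function $\delta\bmu_a$ is a linear combination of the products $g_jf_j$ in which $f_j$ has nonzero $\mathsf T$-weight. This weight is the restriction of a root. By (ii), $g_j$ and $f_j$ have opposite nonzero $\beta$-weights, so their product vanishes on the attracting set. Thus $\delta\bmu_a=(u,a)$ on $V'$ for all $a\in\ft$.
\end{proof}

\begin{lem}
\label{irreducible}
Let $u\ne0$ be orthogonal to $\fs$. Every irreducible component $\CZ$ of $V_\beta\cap\mathsf q^{-1}(\BC u)$ dominates $\BC u$ and has an irreducible zero fiber.
\end{lem}

\begin{proof}
By Lemma~\ref{field}, $\CZ$ is analytically locally the product of a disc in $\BC u$ and a fiber. So $\CZ$ dominates $\BC u$, and its normalization $\CZ'$ has reduced normal fibers.

The good quotient of $\CZ'$ by the connected group $G_\beta$ is proper over $\BC u$. By Stein factorization, $\CZ'$ maps with connected fibers onto a normal irreducible curve that is finite over $\BC u$. Since the fibers of $\CZ'$ are reduced, this curve is unramified over $\BC u$. So it equals $\BC u$. Thus the zero fiber of $\CZ'$ is connected and normal, hence irreducible.
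\end{proof}

We now prove Proposition~\ref{deform}. Let $D\in C$ be the sum of a $Z(G^\vee)$-orbit of components, and let $\wt D$ be the corresponding component of $\mathsf q^{-1}(0)$. Let $S_\beta$ contain its generic point. We use descending induction on the length of $\beta$. If $\xi\in\fs$, the components of $D$ are $\xi$-negative by (iii).

Otherwise, choose $u$ orthogonal to $\fs$ with $\xi(u)\ne0$, and let $L$ be the flat with $u\in L^\circ$. By Lemma~\ref{irreducible}, $\wt D\cap V_\beta$ is the whole zero fiber of some $\CZ$. The closure of $G^\vee\CZ$ defines a $J$-stable family of $r$-cycles in $\CM'$ over $\BC u$. Away from $0$ it is a union of components of $\BC^\times u\times\CM_0^L$. It is invariant under the center of the dual group of $G^L$, since this center is contained in the fibers of $J$ over $L^\circ$.

By Lemma~\ref{spec}(a), the limit of this family lies in $\sigma_L(C^L)$. The limit is a positive multiple of $D$ plus components coming from the boundary of $S_\beta$. These are covered by the induction hypothesis. \hfill$\Box$

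\subsection{Linear independence}
\label{independence}
We first record a property of the spaces $\CV^L$. Let $F$ be a face of the real arrangement defined by $\Gamma$, and let $L_F$ be its complex span. For $f\in\CV^L$, let $(\rho_Ff)(c)$ be the value of $f$ at $p+\eps u$, where $p\in F$ and $u\in c$. Then
\[\rho_F\CV^L\subset\CV^{L\vee L_F},\]
where $L\vee L_F$ is the smallest flat containing $L$ and $F$. This follows from the second equality in~\eqref{V}, since $\rho_F$ turns the factors with $\gamma|_F\ne0$ into constants.

\begin{lem}
\label{walk}
Assume that $\phi^L$ is injective for all flats with $\xi|_L\ne0$. If $D\in C$ and $\phi_D$ vanishes on the chambers meeting $\{\xi>0\}$, then all components of $D$ are $\xi$-negative.
\end{lem}

\begin{proof}
For a $\xi$-negative component $Z$, the elements $r_\lambda$ with $\xi(\lambda)>0$ vanish on $Z$. So $\phi_Z$ vanishes on the chambers in question. By Proposition~\ref{deform}, we may thus assume that $D$ lies in $C'=\sum_{\xi|_L\ne0}\sigma_L(C^L)$, and we must show that $D=0$.

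We use a variant of the random walk operator of~\cite{bhr}. By Proposition~\ref{image}, for $\xi|_L\ne0$ we have a map $\bar\sigma_L=\sigma_L(\phi^L)^{-1}\colon\CV^L\to C'$. Define
\[\Omega=\sum_F\bar\sigma_{L_F}\rho_F\phi\colon C'\to C',\]
where $F$ runs over the faces meeting $\{\xi>0\}$. The hypothesis gives $\Omega D=0$.

This set of faces is $W$-stable. So Lemma~\ref{spec}(b,c) gives
\[\Omega\bar\sigma_L(f)=\sum_F\bar\sigma_{L\vee L_F}(\rho_Ff)\qquad(f\in\CV^L).\]
Each $F\subset L$ contributes $\bar\sigma_L(f)$, and there is at least one such face. The other terms involve larger flats. Thus $\Omega$ preserves the filtration of $C'$ by $\dim L$, and each graded piece is spanned by eigenvectors with positive eigenvalues. Hence $\Omega$ is invertible, and $D=0$.
\end{proof}

We now prove Theorem~\ref{main}(b). The half-space condition is inherited by all $(G^L,N^L)$, and we prove that $\phi$ is injective by induction on $|\Gamma|$. If $N=0$, then $\CM=J$. So $C$ is one-dimensional, and $\phi$ is injective by~\S\ref{mult}.

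If $N\ne0$, let $\xi=\det N$. The half-space condition gives $\xi\ne0$. Since $\xi$ vanishes on the smallest flat, the induction hypothesis allows us to apply Lemma~\ref{walk} to both $\xi$ and $-\xi$. If $\phi_D=0$, every component $Z$ of $D$ is both $\xi$-negative and $(-\xi)$-negative. Then $\phi_Z=0$, which is impossible. So $D=0$.

Hence $\phi\colon C\to\CV$ is an isomorphism. The last assertion of Theorem~\ref{main}(b) now follows from Lemma~\ref{walk} applied to an arbitrary $\xi$. \hfill$\Box$

\section{Applications}

\subsection{Arbitrary representations}
We prove Corollary~\ref{all}. Let $\widehat\CM_0$ be the zero fiber for $(G\times\Gm,N)$, and put $\ff=\ff(G\times\Gm,N)=\ff_++\ff_-$. By~\cite[Proposition 3.18, \S3(ix)]{bfn1}, $\CM_0$ is the affine quotient of $\widehat\CM_0$ by the $\Gm$-action defined by $m$. The zero fiber of $\CM^+$ is the geometric quotient of the open set where some function of positive degree is nonzero. So its components correspond to the components of $\widehat\CM_0$ that are not $m$-negative. Theorem~\ref{main}(b) gives (a).

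If a component of $\widehat\CM_0$ is neither $m$-negative nor $(-m)$-negative, its general orbits are closed and one-dimensional. Such components map onto distinct components of $\CM_0$. Modulo the center, their number is $\dim\ff_++\dim\ff_--\dim\ff=\dim(\ff_+\cap\ff_-)$.

Conversely, suppose that a component $Z$ has an image of dimension $r$. We may assume that $m\in\Gamma_0$. The spectrum of $\gr\BC[Z]$ is equidimensional, so it is the union of the $\on{Spec}K_c$ with $\phi_Z(c)\ne0$. Its ring of invariants has dimension $r$. Hence one of these chambers has a facet in $\{m=0\}$. If $N$ has no zero weight, this hyperplane is not the kernel of a weight or a root. So $\phi_Z\in\CV$ does not jump across it. Therefore $Z$ is neither $m$-negative nor $(-m)$-negative. This proves (b). \hfill$\Box$

For example, let $G=\on{SL}(2)$ and $N=\BC^2$. Then $\dim\ff(G,N)=1$, while $\ff_+=\ff_-$ has dimension $2$. So $\CM_0$ has two components, and the half-space condition in Theorem~\ref{main}(b) cannot be dropped.

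\subsection{Quivers}
We prove Corollary~\ref{quiver}. The Coulomb branch does not depend on the orientation~\cite[\S6(viii)]{bfn1}. For an acyclic orientation the weights lie in an open half-space.

All elements of $\Gamma$ have the form $x_a-x_b$ or $x_a$. So each $\Gamma^{s,s'}$ consists of the elements vanishing on some flat. Sending $t$ to infinity along this flat, we see that $\CY(G^{s,s'},N^{s,s'})\subset\CY(G,N)$. Hence $\CV=\CX(G,N)$.

Add to the quiver a vertex $\infty$ of dimension $1$, joined to $i$ by $w_i$ edges. Let $\fn\subset\fn_\infty$ be the negative parts of the two Kac--Moody algebras. By Lusztig's theorem~\cite[Chapters 13, 33]{lu}, $\CX(G,N)^*$ is the part of $U(\fn_\infty)$ of degree $\alpha_\infty+\sum v_i\alpha_i$. An ordering of the coordinates $x_a$ and of $0$ corresponds to a monomial in the Chevalley generators.

Let $\xi=\sum x_a$. An ordering is compatible with $\xi>0$ iff its largest element is not $0$. So by Theorem~\ref{main}(b), the number of $\xi$-negative components is the dimension of the above graded part of $U(\fn_\infty)/U(\fn_\infty)\fn$. In degree one in $\alpha_\infty$, this quotient is the integrable highest weight module generated by $f_\infty$, that is, $V(\lambda)$. So the number is $\dim V(\lambda)_\mu$. Reversing the monomials gives the same number for $-\xi$.

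Finally, the attracting set lies in $\CM_0$. Indeed, suppose that $t\in\ft$ has a nonzero coordinate. Let $\nu$ be the sum of the basic cocharacters over all coordinates with this value. By (A3), $z^\nu$ is an invertible function of nonzero degree on the fiber over $t$. So no point of this fiber is attracted. \hfill$\Box$

\subsection{Pairs are necessary}
\label{example}
Let $G=\on{GL}(3)$ and $N=\on{Sym}^2\BC^3$. There are $4$ orbits, so the zero moment level of $T^*N$ has $4$ components. There are $5$ simple equivariant perverse sheaves on which $-1\in G$ acts trivially. So $\dim\CX(G,N)\leq5$. By Proposition~\ref{linear}, the fixed loci of single elements give a space of dimension at most $5$.

Now take $s=\on{diag}(-1,1,1)$ and $s'=\on{diag}(1,-1,1)$. Then $\Gamma^{s,s'}=\{2x_1,2x_2,2x_3\}$. A suitable single element gives $\{x_1+x_2,2x_3\}$. By~\eqref{V}, the space $\CV$ contains the averages of
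\[1,\quad H_{x_1},\quad H_{x_1}H_{x_2},\quad H_{x_1}H_{x_2}H_{x_3},\quad H_{x_1+x_2},\quad H_{x_1+x_2}H_{x_3}.\]
Their symbols are nonzero and belong to different $W$-orbits of flats, so they are linearly independent. Hence $\CM_0$ has at least $6$ irreducible components.

\begin{thebibliography}{MQYZ}

\bibitem[BKK]{bkk} P.~Baumann, J.~Kamnitzer, A.~Knutson, {\em The Mirkovi\'c--Vilonen basis and Duistermaat--Heckman measures}, Acta Math. {\bf227} (2021).

\bibitem[BZSV]{bzsv} D.~Ben-Zvi, Y.~Sakellaridis, A.~Venkatesh, {\em Relative Langlands duality}, arXiv:2409.04677.

\bibitem[BHR]{bhr} P.~Bidigare, P.~Hanlon, D.~Rockmore, {\em A combinatorial description of the spectrum for the Tsetlin library and its generalization to hyperplane arrangements}, Duke Math. J. {\bf99} (1999).

\bibitem[BFG]{bfg} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, {\em Uhlenbeck spaces via affine Lie algebras}, Progr. Math. {\bf244} (2006).

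\bibitem[BFN1]{bfn1} A.~Braverman, M.~Finkelberg, H.~Nakajima, {\em Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. {\bf22} (2018).

\bibitem[BFN2]{bfn2} \bysame, {\em Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. {\bf23} (2019).

\bibitem[BFN3]{bfn3} \bysame, {\em Ring objects in the equivariant derived Satake category arising from Coulomb branches}, Adv. Theor. Math. Phys. {\bf23} (2019).

\bibitem[BFT]{bft} A.~Braverman, M.~Finkelberg, R.~Travkin, {\em Relative Langlands duality and Koszul duality}, arXiv:2604.14085.

\bibitem[FGT]{fgt} M.~Finkelberg, V.~Ginzburg, R.~Travkin, {\em Lagrangian subvarieties of hyperspherical varieties}, Geom. Funct. Anal. {\bf35} (2025), 254--282.

\bibitem[FS]{fs} M.~Finkelberg, V.~Schechtman, {\em Localization of $\mathfrak u$-modules. I. Intersection cohomology of real arrangements}, arXiv:hep-th/9411050; Part I of Lecture Notes in Math. {\bf1691}.

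\bibitem[G]{gi} V.~Ginzburg, {\em Pointwise purity, derived Satake, and symplectic duality}, arXiv:2508.15958.

\bibitem[HL]{hl} D.~Halpern-Leistner, {\em The derived category of a GIT quotient}, J. Amer. Math. Soc. {\bf28} (2015).

\bibitem[HKW]{hkw} J.~Hilburn, J.~Kamnitzer, A.~Weekes, {\em BFN Springer theory}, arXiv:2004.14998.

\bibitem[KSh]{ksh} G.~Kapon, G.~Shtotland, {\em On representations of Weyl groups attached to spherical varieties}, arXiv:2607.24108.

\bibitem[KS]{ks} M.~Kapranov, V.~Schechtman, {\em Perverse sheaves over real hyperplane arrangements}, Ann. of Math. {\bf183} (2016).

\bibitem[KV]{kv} S.~Khoroshkin, A.~Varchenko, {\em Quiver $D$-modules and homology of local systems over an arrangement of hyperplanes}, Int. Math. Res. Pap. (2006); arXiv:math/0510451.

\bibitem[K]{ki} F.~Kirwan, {\em Cohomology of quotients in symplectic and algebraic geometry}, Princeton University Press, 1984.

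\bibitem[LL]{ll} A.~Leroux-Lapierre, {\em Category $\mathcal O$ and asymptotic characters}, arXiv:2507.16215.

\bibitem[Lun]{luna} D.~Luna, {\em Adh\'erences d'orbite et invariants}, Invent. Math. {\bf29} (1975).

\bibitem[Lus]{lu} G.~Lusztig, {\em Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem[MQYZ]{mqyz} J.-J.~Ma, C.~Qiu, Z.~Yun, J.~Zou, {\em Theta correspondence and Springer correspondence}, arXiv:2512.13020.

\bibitem[MV]{mv} I.~Mirkovi\'c, K.~Vilonen, {\em Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. {\bf166} (2007).

\bibitem[N]{na} H.~Nakajima, {\em Towards geometric Satake correspondence for Kac--Moody algebras: Cherkis bow varieties and affine Lie algebras of type $A$}, arXiv:1810.04293.

\bibitem[O]{oh} T.~Ohmoto, {\em Equivariant Chern classes of singular algebraic varieties with group actions}, Math. Proc. Cambridge Philos. Soc. {\bf140} (2006).

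\bibitem[SV]{sv} V.~Schechtman, A.~Varchenko, {\em Arrangements of hyperplanes and Lie algebra homology}, Invent. Math. {\bf106} (1991).

\bibitem[VG]{vg} A.~Varchenko, I.~Gelfand, {\em Heaviside functions of a configuration of hyperplanes}, Funct. Anal. Appl. {\bf21} (1987).

\bibitem[W1]{we1} B.~Webster, {\em Koszul duality between Higgs and Coulomb categories $\mathcal O$}, arXiv:1611.06541.

\bibitem[W2]{we2} \bysame, {\em On the geometry of Coulomb branches}, arXiv:2607.15177.

\end{thebibliography}

\end{document}
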